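\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\so}{\mathfrak{so}}
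\newcommand{\p}{\mathfrak{p}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}

\begin{document}

\title[Generating functions of special cycles]{Completed generating functions of special cycles over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kudla and Millson proved that the special cycles of a quadratic space over a totally real field are the Fourier coefficients of a holomorphic modular form. In this paper, we remove the hypothesis on the field, in every dimension and genus. At a complex place, holomorphy is replaced by a first order system, which in weight $3/2$ is the Dirac equation on hyperbolic $3$-space. We then complete the generating functions attached to chains with boundary and to locally harmonic forms. This yields analogues of mock theta functions over imaginary quadratic fields, with linking numbers as coefficients. Finally, we prove a converse theorem in weight $3/2$ and deduce that, over any number field, the cusp forms of this weight have a basis with integral Fourier coefficients.
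\end{abstract}
\maketitle

\section{Introduction and statement of results}
\noindent
Throughout, $F$ denotes a number field with at least one complex place. Over $\Q$, the geodesics attached to binary quadratic forms of discriminant $D$ give rise to two generating functions. The first is built from Zagier's cusp forms $f_D$, which are dual to the geodesics, and is modular of half-integral weight \cite{Shintani,KZ}. The second is built from the locally harmonic Maass forms of \cite{BKK}, which jump across the geodesics. Bringmann, Kane, and Zwegers \cite{BKZ} showed that it becomes modular once incomplete gamma functions are added, as happens for Zwegers' indefinite theta functions \cite{Zwegers}.

These results belong to a general picture. Kudla and Millson \cite{KM87,KM90} proved that the intersection numbers of special cycles with a fixed compact cycle are the coefficients of a holomorphic Hilbert--Siegel modular form. Replacing the fixed cycle by a chain leads to completed indefinite theta functions \cite{ABMP,FK}, while replacing the special cycles by Green currents leads to completions like that of \cite{BKZ} (see \cite{ES,CF}). This theory has been developed over totally real fields (see \cite{GT,LZZ} for recent accounts), and there are two obstacles at a complex place. The symmetric space of $\Sp_{2r}(\C)$ is not Hermitian, so there are no $q$-series. Moreover, restriction of scalars gives Kudla--Millson forms whose degree exceeds the codimension of the cycles. Here we construct the theory over an arbitrary number field.

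We first define the cycles. Let $V$ be a nondegenerate quadratic space over $F$ of dimension $n$, and let $1\leq r<n$. We write $Q(x):=\frac12((x_i,x_j))_{i,j}$ for $x\in V^r$. Let $G=\prod_{v\mid\infty}G_v$ be the identity component of $\SO(V\otimes_\Q\R)$ and $\D=\prod_v\D_v$ its symmetric space. At a real place, $V_v$ has signature $(p_v,q_v)$, where we assume $p_v\geq r$, and $\D_v$ consists of the negative $q_v$-planes. At a complex place, a point $\tau\in\D_v$ is a decomposition $V_v=V_\tau\oplus iV_\tau$ with $V_\tau$ real and positive definite.

Call $T\in\Sym_r(F)$ \emph{positive} if it is nonsingular and positive definite at all real places. For such $T$ we fix $a_T\in\GL_r(F\otimes\R)$ with $a_T^ta_T=2T$. If $Q(x)=T$, then $xa_T^{-1}$ is an orthonormal frame at each archimedean place, and we set
$$
\D_x:=\left\{\tau\in\D:\ \tau_v\perp x\text{ for }v\text{ real},\quad xa_T^{-1}\in V_{\tau_v}^r\text{ for }v\text{ complex}\right\}.
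$$
This is a totally geodesic copy of the symmetric space of the stabilizer of $x$. Its codimension is
$$
\kappa:=\sum_{v\text{ real}}rq_v+\sum_{v\text{ complex}}\nu,\qquad \nu:=rn-\frac{r(r+1)}2 .
$$
At real places we co-orient it as in \cite{KM90}. At a complex place, $G_v$ acts transitively on orthonormal frames with connected stabilizer, and we transport a fixed co-orientation. Let $\varphi$ be a Schwartz function on $V(\A_f)^r$ and $\Gamma\subset \SO(V)\cap G$ a discrete torsion-free subgroup fixing $\varphi$. The \emph{special cycles} on $Y:=\Gamma\backslash\D$ are defined by the $\Gamma$-invariant, locally finite sums
$$
Z(T):=\sum_{Q(x)=T}\varphi(x)\D_x .
$$

We next describe the automorphic forms. Put $k:=n-r-1$. Let $K'_v$ be the standard maximal compact subgroup of the metaplectic group at $v$, which we replace by $\Sp_{2r}(\C)$ when $v$ is complex. Let $\p'_v$ be the complexified noncompact part of the Lie algebra.
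\begin{itemize}
\item For real $v$, set $\sigma_v:=\det^{n/2}$, and let $\mathfrak D_v\subset\p'_v\otimes\sigma_v$ correspond to the weight lowering operators.
\item For complex $v$, let $\sigma_v$ be the representation of $K'_v=\Sp(r)$ of highest weight $(k,\dots,k)$. Let $\mathfrak D_v$ be the sum of all constituents of $\p'_v\otimes\sigma_v$ except the one of highest weight $(k+2,k,\dots,k)$.
\end{itemize}
Put $\sigma:=\bigotimes_v\sigma_v$. A smooth function $f(g,s)$ of $g\in\Mp_{2r}(\A)$, linear in $s\in\sigma$, is \emph{modular of weight $\sigma$} if it is left invariant under $\Sp_{2r}(F)$ and $f(gk',s)=f(g,k's)$ for $k'\in K'_v$. We often suppress $s$. The \emph{lowering operator} $L_v$ sends $f$ to the restriction of $X\otimes s\mapsto Xf(\cdot,s)$ to $\mathfrak D_v\otimes\bigotimes_{v'\neq v}\sigma_{v'}$. We call $f$ \emph{monogenic} if $L_vf=0$ for all $v$. At a real place this means that $f$ is holomorphic of weight $n/2$. At a complex place with $(n,r)=(3,1)$, the operator $L_v$ is the Dirac operator on hyperbolic $3$-space $\H^3$.

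The role of $q^T$ is played by a function $W_T=\prod_{v\mid\infty}W_{T,v}$, which does not depend on $V$ except through $n$. Let $\bn(u)$ and $\bm(a)$ be the usual elements of the Siegel parabolic, and let $e(t):=e^{2\pi it}$. At a real place,
\begin{equation}\label{eqn:Wreal}
W_{T,v}\big(\bn(u)\bm(y^{\frac12})\big)=\det(y)^{\frac n4}e\big(\tr T(u+iy)\big).
\end{equation}
At a complex place, $W_{T,v}$ is defined in \eqref{eqn:Wdef}. On a highest weight vector it is the nowhere vanishing matrix Bessel function
\begin{equation}\label{eqn:Wcomplex}
W_{T,v}\big(\bn(u)\bm(a)\big)=e(2\re\tr Tu)\,|\det a|^n\det(a_Ta)^k\int_X e^{-2\pi|\xi a_Ta|^2}d\xi .
\end{equation}
Here $X:=\{\xi\in M_{n\times r}(\C):\xi^t\xi=1\}$, and $d\xi$ is a nonzero multiple of the invariant measure. For $r=1$ and $a=\sqrt y$, this is a constant multiple of
$$
y^{\frac n2}\left(\frac{a_T}{|a_T|}\right)^{n-2}K_{\frac n2-1}(4\pi|T|y)\,e(2\re Tu).
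$$

\begin{theorem}\label{thm:cycles}
For every compact $\kappa$-cycle $C$ in $Y$, there is a monogenic automorphic form $\Theta_C$ of weight $\sigma$ on $\Mp_{2r}(\A)$ with the following property. For archimedean $g$ and nonsingular $T$, its $T$-th Fourier coefficient is
$$
\big(C\cdot Z(T)\big)\,W_T(g)
$$
if $T$ is positive, and is zero otherwise. For $r=1$, the constant term is $\varphi(0)$ times the integral over $C$ of a $G$-invariant form, and it vanishes if $n$ is odd.
\end{theorem}

\begin{remarks}\
\begin{enumerate}
\item Nonzero examples exist in every genus. Suppose that $F$ has a real place, $V$ is positive definite at all real places, $\Gamma$ is arithmetic, $n-r$ is odd, and $\varphi\geq0$. The map $H^*(\SO(n),\R)\to H^*(\SO(n-r),\R)$ is onto, so the volume form of $\D_x$ extends to a $G$-invariant form on $\D$. Hence every nonzero $Z(T)$ has nonzero class on the compact manifold $Y$.
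\item For $r\geq2$ we do not compute the coefficients with singular index. We also treat only cycles with constant coefficients.
\end{enumerate}
\end{remarks}

If $C$ has a boundary, then the generating function has to be completed. For this we define in \eqref{eqn:psiT} explicit $(\kappa-1)$-forms $\psi_T(g)$ on $Y$, singular along $Z(T)$, which correspond to the sums of incomplete gamma functions in \cite{BKZ}. A smooth $\kappa$-chain is \emph{in general position} if its simplices are transverse to all $\D_x$ with $\varphi(x)\neq0$ and their faces miss them.

\begin{theorem}\label{thm:chains}
For every compact $\kappa$-chain $C$ in general position, there is a function $\Theta_C$, modular of weight $\sigma$, with the following properties.
\begin{enumerate}
\item For positive $T$, its $T$-th Fourier coefficient is
$$
\big(C\cdot Z(T)\big)W_T(g)+\int_{\partial C}\psi_T(g).
$$
\item Each $L_v\Theta_C$ is the integral over $\partial C$ of a theta function.
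\end{enumerate}
\end{theorem}

The same construction completes the generating function of locally harmonic forms. If $Y$ is compact, let $\mathcal F_T$ be the unique coexact current for which $\delta_{Z(T)}-d\mathcal F_T$ is a harmonic form. It is harmonic away from $Z(T)$. Let $\mathcal G_T(g)$ be the coexact part of $\psi_T(g)$.

\begin{corollary}\label{cor:local}
Suppose that $Y$ is compact. Then there is a smooth $(\kappa-1)$-form $\widehat\Psi(g)$ on $Y$, modular of weight $\sigma$ in $g$, whose $T$-th Fourier coefficient is $\mathcal F_TW_T(g)+\mathcal G_T(g)$ for every positive $T$.
\end{corollary}

Theorem \ref{thm:chains} becomes elementary for binary forms $P=[a,b,c]$ over an imaginary quadratic field. Let $D:=b^2-4ac$, and for $D\neq0$ let $S_P\subset\H^3$ be the geodesic joining the roots of $P$. For $\tau=(\tau_1,\tau_2)\in\C\times\R_{>0}=\H^3$, put
$$
M_P(\tau):=2|a|^2\tau_2^2+|2a\tau_1+b|^2+2|P(\tau_1,1)|^2\tau_2^{-2}.
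$$
For $P\neq0$, define a closed $1$-form $\eta_P$ by $\SL_2(\C)$-equivariance and
$$
\eta_{[0,b,0]}:=\frac{d\left(\frac12\log\left(|\tau_1|^2+\tau_2^2\right)+i\arg\tau_1\right)}{2\pi ib},\qquad \eta_{[0,0,c]}:=\frac{d\tau_1}{2\pi ic}.
$$
For a closed curve $\gamma$ and $D\ne0$, the integer $\sqrt D\int_\gamma\eta_P$ is the linking number of $\gamma$ and $S_P$. It takes the place of Zwegers' difference of signs. For a coset $\mathcal L$ of a lattice of binary forms over $F$, $u\in\C$, and $y>0$, we set
\begin{align*}
\Psi_\gamma(u,y)&:=y\sum_{P\in\mathcal L,\ D\neq0}\left(\int_\gamma\begin{pmatrix}\overline{\eta_P}\\ \eta_P\end{pmatrix}\right)e^{-4\pi|D|y}\,e(2\re Du),\\
\Psi^*_\gamma(u,y)&:=-y\sum_{P\in\mathcal L,\ P\neq0}\left(\int_\gamma e^{-4\pi M_Py}\begin{pmatrix}\overline{\eta_P}\\ \eta_P\end{pmatrix}\right)e(2\re Du).
\end{align*}

\begin{corollary}\label{cor:Bianchi}
Let $F$ be imaginary quadratic, and let $\gamma$ be a closed geodesic polygon which misses $S_P$ for all $P\in\mathcal L$. Then both series converge absolutely, and $\Psi_\gamma+\Psi_\gamma^*$ is a spinor on $\H^3$ that is invariant under a subgroup of finite index in $\SL_2(\mathcal O_F)$.
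\end{corollary}

Here a spinor is a $\C^2$-valued, $\operatorname{SU}(2)$-equivariant function on $\SL_2(\C)$, evaluated at $\bn(u)\bm(\sqrt y)$.

Our last result is a converse to Theorem \ref{thm:cycles}. Take $(n,r)=(3,1)$, and let $\mathcal S$ be the space of genuine monogenic cusp forms of weight $\sigma$ on $\Mp_2(\A)$, of all levels. These are the cusp forms of weight $3/2$ over $F$. They do not live on a Shimura variety, and they are not cohomological. Nevertheless, their Fourier expansions have an integral structure.

\begin{theorem}\label{thm:converse}
The space $\mathcal S$ is spanned by unary theta functions and the generating functions $\Theta_C$ of ternary spaces. It has a basis of forms $\sum_Tc(T)W_T$ with $c(T)\in\Z$ for all $T$.
\end{theorem}

\begin{remark}
For $r=1$ and $n\leq4$, theta lifts over fields with complex places, and their relation to periods and $L$-values, were studied by Waldspurger \cite{Waldspurger}, Friedberg \cite{Friedberg}, Hida \cite{Hida}, and Kojima \cite{Kojima}. Our overall strategy is that of Kudla and Millson, and integration over chains follows Funke and Kudla \cite{FK}. The use of a Koszul complex to study the cohomology of the Weil representation is due to Bergeron, Millson, and Ralston \cite{BMR}, who treated $\SO(n,1)$. The new ingredients are a Schwartz form for $\SO(n,\C)$ built from the Leray form of $Q$, its identification with a section of the canonical sheaf of a null cone, and the evaluation of its fiber integral.
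\end{remark}

We proceed as follows. The theta kernel is constructed in Section \ref{sec:theta}, and its image under the lowering operators is determined in Section \ref{sec:lowering}. In Section \ref{sec:converge} we compute $W_T$ and construct $\psi_T$. Section \ref{sec:modularity} contains the proofs of Theorems \ref{thm:cycles} and \ref{thm:chains} and their corollaries, and Section \ref{sec:converse} that of Theorem \ref{thm:converse}.

\section{Theta functions}\label{sec:theta}
Let $\omega$ be the Weil representation for the standard additive character. Fix an archimedean place $v$ and a point $\tau_0\in\D_v$, with stabilizer $K$ and Cartan decomposition $\mathfrak k\oplus\p$. Let $\mathcal P$ be the space of polynomials on $V_v^r$, viewed as a real vector space, times the Gaussian of $\tau_0$. Put
$$
\mathcal C_v^j:=\Big(\mathcal P\otimes{\textstyle\bigwedge^j}\p^*\Big)^{K}.
$$
For $s\in\mathcal C_v^j$ and $x\in V_v^r$, we obtain a $j$-form $s(x)$ on $\D_v$ whose value at $h\tau_0$ is the translate of the value of $s$ at $h^{-1}x$. The exterior derivative becomes $d=\sum_iX_i^*\wedge\omega(X_i)$, where $X_i$ runs through a basis of $\p$. It commutes with the metaplectic group.

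At real places we use the following result \cite{KM87,KM90}.

\begin{theorem}[Kudla--Millson]\label{thm:KM}
For real $v$ there is a closed form $s_{\rm KM}\in\mathcal C_v^{rq_v}$ of weight $n/2$ which every weight lowering operator maps into $d\mathcal C_v^{rq_v-1}$. If $Q(x)=T$ is positive definite, then the integral of $\omega(g)s_{\rm KM}(x)$ over a normal fiber of $\D_{x,v}$ is the function $W_{T,v}(g)$ of \eqref{eqn:Wreal}.
\end{theorem}

We identify $\sigma_v$ with $\C s_{\rm KM}$ for real $v$.

Now let $v$ be complex. Choose an orthonormal basis, so that $V_v^r=M_{n\times r}(\C)$, $V_{\tau_0}=\R^n$, and $K=\SO(n)$. We identify $\p=i\,\so(n)$ with $\so(n)$. The Gaussian is $e^{-2\pi|x|^2}$, and
$$
\omega(\bn(u))f(x)=e\big(2\re\tr uQ(x)\big)f(x),\qquad \omega(\bm(a))f(x)=|\det a|^nf(xa).
$$
For each entry of $x$, consider the commuting operators
$$
z:=\frac12\left(x-\frac1{2\pi}\frac{\partial}{\partial\overline x}\right),\qquad w:=\frac12\left(\overline x-\frac1{2\pi}\frac{\partial}{\partial x}\right).
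$$
Applying them to the Gaussian identifies $\mathcal P$ with the ring $R:=\C[z,w]$ of polynomials on $M_{n\times2r}(\C)$. Note that $p(z)$ corresponds to $p(x)e^{-2\pi|x|^2}$.

We recall two standard facts about this Fock model \cite{Howe,AB}. First, $K'_v$ acts by linear substitutions in the rows of $(z,w)$, and its complexification $K'_\C$ is the symplectic group of $\C^r\oplus\C^r$. Second, each element of $\p'_v$ acts as the sum of multiplication by an $\operatorname{O}(n)$-invariant quadratic polynomial and a homogeneous second order operator with constant coefficients. Every invariant quadratic polynomial occurs in this way.

Write $z_i,w_i\in\C^n$ for the columns, and define $\mu\in R\otimes\so(n)^*$ by
$$
\mu(z,w)(A):=\sum_{i=1}^r(Az_i,w_i).
$$
Its components are the symplectic products of the rows of $(z,w)$.

\begin{lemma}\label{lem:d}
On $\mathcal C_v^\bullet$ we have
$$
d=4\pi i\left(\mu(z,w)+\frac1{16\pi^2}\mu(\partial_z,\partial_w)\right)\wedge\,.
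$$
\end{lemma}
\begin{proof}
The element $iA\in\p$ acts by $-i(Ax,\partial_x)+i(A\overline x,\partial_{\overline x})$, summed over the columns. Substitute
$$
x=z+\tfrac1{4\pi}\partial_w,\quad \overline x=w+\tfrac1{4\pi}\partial_z,\quad \partial_x=\tfrac12\partial_z-2\pi w,\quad \partial_{\overline x}=\tfrac12\partial_w-2\pi z.
$$
The terms that preserve the degree cancel because $A$ is antisymmetric.
\end{proof}

If $z\in M_{n\times r}(\C)$ has rank $r$, then the differential $dQ_z$ maps onto $\Sym_r(\C)$. Its kernel has dimension $\nu$ and carries the Leray form $\vol_z$, the quotient of the standard holomorphic volume forms of $M_{n\times r}(\C)$ and $\Sym_r(\C)$. We define
\begin{equation}\label{eqn:Omega}
\Omega(z)(A_1,\dots,A_\nu):=\vol_z(A_1z,\dots,A_\nu z)\qquad\big(A_j\in\so(n,\C)\big).
\end{equation}

\begin{lemma}\label{lem:Omega}
The function $\Omega$ is a polynomial, does not vanish at any $z$ of rank $r$, and satisfies $\Omega(za)=\det(a)^k\Omega(z)$. It is a closed element of $\mathcal C_v^\nu$ with $\mu\wedge\Omega=0$, and it is a highest weight vector of weight $(k,\dots,k)$ for $K'_v$.
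\end{lemma}
\begin{proof}
The matrices of rank less than $r$ have codimension $n-r+1\geq2$, so $\Omega$ extends to a polynomial. It is $\SO(n,\C)$-equivariant by construction. The map $z\mapsto za$ multiplies the two volume forms by $\det(a)^n$ and $\det(a)^{r+1}$, which gives the homogeneity. Since $\Omega$ is also fixed by the substitutions $w\mapsto w+zB$, it is a highest weight vector.

Suppose that $z$ has rank $r$. The kernel of $A\mapsto Az$ has dimension $\binom{n-r}2$, so its image has dimension $\nu$ and equals $\ker dQ_z$. Thus $\Omega(z)$ is the pullback of a nonzero form of top degree on this image. The form $\mu(z,w)$ is pulled back from the same space, whence $\mu\wedge\Omega=0$. The second term in Lemma \ref{lem:d} kills $\Omega$ because $\Omega$ does not involve $w$.
\end{proof}

We identify $\sigma_v$ with the $K'_v$-span of $\Omega$. Taking wedge products over the archimedean places, in a fixed order, realizes $\sigma$ as a space of closed $\kappa$-forms with Schwartz coefficients. Our theta kernel is
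\begin{equation}\label{eqn:theta}
\theta(g,s):=\sum_{x\in V^r}\omega(g)(\varphi\otimes s)(x)\qquad(s\in\sigma).
\end{equation}
It is a closed $\kappa$-form on $Y$. By Weil's theorem \cite{Weil}, it is modular of weight $\sigma$ in $g$. It has moderate growth in $g$, uniformly on compact subsets of $Y$.

\section{The lowering operator}\label{sec:lowering}
In this section $v$ is complex. We show that $L_v\theta$ is exact by computing the cohomology of the leading term of $d$. Let $H$ be the $\nu$-th cohomology of the Koszul complex $\left(R\otimes\bigwedge^\bullet\so(n)^*,\ \mu\wedge\right)$, graded by polynomial degree. Write $\sigma(\lambda)$ for the representation of $K'_v$ of highest weight $\lambda$.

\begin{lemma}\label{lem:Koszul}
There is an embedding of graded $K'_v$-modules
$$
H^K\hookrightarrow\bigoplus_{a_1\geq\dots\geq a_r\geq0}\sigma(k+2a_1,\dots,k+2a_r),
$$
where each summand is placed in degree $rk+2(a_1+\dots+a_r)$.
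\end{lemma}
\begin{proof}
Let $I\subset R$ be the ideal generated by the components of $\mu$. Its zero set $\mathcal N$ consists of the matrices whose rows span an isotropic subspace of $\C^{2r}$. Let $\Lambda$ be the tautological bundle on the Lagrangian Grassmannian $\mathrm{LG}$, and let $\widetilde{\mathcal N}$ be the total space of $\Lambda\otimes\C^n$. The natural map $\widetilde{\mathcal N}\to\mathcal N$ is surjective and is an isomorphism over the set $\mathcal N^\circ$ of matrices of rank $r$. Hence $\mathcal N$ is irreducible of dimension $rn+\frac{r(r+1)}2$, that is, of codimension $\nu$.

Every point of $\mathcal N^\circ$ is $K'_\C$-equivalent to a point $(z,0)$. At such a point the differential of $\mu$ has rank $\dim\so(n,\C)z=\nu$. The scheme defined by $I$ is therefore smooth along $\mathcal N^\circ$.

Since $R$ is Cohen--Macaulay, $I$ contains a regular sequence of length $\nu$, generating an ideal $J$. By \cite[Proposition 1.6.10 and Theorem 1.6.16]{BH},
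$$
H\cong\operatorname{Ext}^\nu_R(R/I,R)\cong\operatorname{Hom}_R(R/I,R/J).
$$
An associated prime of the last module contains $I$ and has height $\nu$, so it is the prime ideal of $\mathcal N$. Consequently $H$ restricts injectively to $\mathcal N^\circ$. There the sheaf $\mathcal{E}xt^\nu$ is the canonical bundle, because $\mathcal N^\circ$ is smooth. The complement of $\mathcal N^\circ$ in $\widetilde{\mathcal N}$ has codimension $n-r+1\geq2$, so sections of this bundle extend to $\widetilde{\mathcal N}$.

The canonical bundle of $\mathrm{LG}$ is $\det(\Lambda^*)^{-r-1}$, and hence that of $\widetilde{\mathcal N}$ is the pullback of $\det(\Lambda^*)^{k}$. We obtain an injection
$$
H\hookrightarrow\bigoplus_{j\geq0}H^0\left(\mathrm{LG},\ \det(\Lambda^*)^k\otimes\Sym^j(\Lambda^*\otimes\C^n)\right).
$$
It is $K\times K'_v$-equivariant and respects the grading up to a constant shift. As $r<n$, the fundamental theorems of invariant theory identify the $K$-invariants in $\Sym(\Lambda^*\otimes\C^n)$ with $\Sym(\Sym^2\Lambda^*)$. This is the sum of the Schur functors of $\Lambda^*$ for the partitions $(2a_1,\dots,2a_r)$, and the Borel--Weil theorem gives the stated representations.

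It remains to find the shift. The cocycle $\Omega$ has degree $rk$ and type $\sigma(k,\dots,k)$. Its class is nonzero, since coboundaries vanish on $\mathcal N$ while $\Omega$ does not. Thus $j=0$ corresponds to degree $rk$.
\end{proof}

The following proposition replaces the holomorphy theorem of Kudla and Millson.

\begin{proposition}\label{prop:lowering}
The map $X\otimes s\mapsto\omega(X)s$ sends $\mathfrak D_v$ into $d\mathcal C_v^{\nu-1}$. Moreover, the center of the enveloping algebra of $\Sp_{2r}(\C)$ acts on $\sigma_v$ by scalars modulo $d\mathcal C_v^{\nu-1}$.
\end{proposition}
\begin{proof}
Let $\alpha\in\mathcal C_v^\nu$ be closed and $K'_v$-isotypic, with leading homogeneous part $\alpha_j$ of degree $j$. By Lemma \ref{lem:d}, $\mu\wedge\alpha_j=0$. Suppose that the class of $\alpha_j$ in $H^K$ vanishes. Averaging over $K$ and projecting to the $K'_v$-type of $\alpha$, we may write $\alpha_j=4\pi i\,\mu\wedge\beta$ with $\beta\in\mathcal C_v^{\nu-1}$ of that type and of degree $j-2$. Subtracting $d\beta$ from $\alpha$ removes $\alpha_j$ and otherwise changes only the part of degree $j-4$.

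If $\alpha$ comes from $\mathfrak D_v$, then it has parts of degrees $rk+2$ and $rk-2$ only. By Lemma \ref{lem:Koszul}, its type does not occur in $H^K$ in degree $rk+2$, and $H^K$ vanishes in degrees below $rk$. The procedure therefore reduces $\alpha$ to zero.

If $\alpha$ is any closed form of type $\sigma_v$, the only possible obstruction lies in degree $rk$, where $H^K$ is represented by $\sigma_v$. Hence $\alpha\in\sigma_v+d\mathcal C_v^{\nu-1}$, and the second claim follows from Schur's lemma.
\end{proof}

\section{Convergence and singularities}\label{sec:converge}
We begin with the fiber integral at a complex place. Let $x_0\in X$ consist of the first $r$ basis vectors. Its stabilizer is $G_0:=\SO(n-r,\C)$, and we put $K_0:=G_0\cap K$. Let $\mathfrak n\subset\p$ be the normal space to $G_0\tau_0$ at $\tau_0$, and let $N:=\exp(\mathfrak n)\tau_0$. Define
\begin{equation}\label{eqn:Wdef}
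W_{T,v}(g,s):=\int_N\big(\omega(g)s\big)(x_0a_T).
\end{equation}
The integral converges by \eqref{eqn:growth} below.

\begin{proposition}\label{prop:W}
For $s=\Omega$, the function $W_{T,v}$ is given by \eqref{eqn:Wcomplex}.
\end{proposition}
\begin{proof}
Put $f(\xi):=e^{-2\pi|\xi a_Ta|^2}$. Let $\xi:G_v\to X$ be the map $h\mapsto h^{-1}x_0$, and let $\varpi:=h^{-1}dh$. After removing the factors in front of the integral in \eqref{eqn:Wcomplex}, the integrand of \eqref{eqn:Wdef} is the form $\alpha$ whose pullback to $G_v$ is
$$
f(\xi)\,\Omega(\xi)\left(\frac{\varpi-\overline\varpi}{2i}\right).
$$
We must show that $\int_N\alpha$ is a nonzero constant times $\int_Xf\,\vol\wedge\overline{\vol}$.

Since $d\xi=-\varpi\xi$, the part of $\alpha$ of type $(\nu,0)$ is $(-2i)^{-\nu}\xi^*(f\vol)$. The form $\xi^*\vol$ is right invariant. Choose a right invariant holomorphic form $\beta$ such that $\vol_G:=\xi^*\vol\wedge\beta$ is a nonzero holomorphic form of top degree. Then $\vol_G$ is bi-invariant, and
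\begin{equation}\label{eqn:wedge}
\alpha\wedge\overline{\vol_G}=(-2i)^{-\nu}\,\xi^*\big(f\vol\wedge\overline{\vol}\big)\wedge\overline\beta .
\end{equation}

We integrate \eqref{eqn:wedge} over $\exp(\mathfrak n)K$ in two ways. This manifold fibers over $N$ with fibers $hK$. Since $K$ is a real form of $G_v$, the integral of $\overline{\vol_G}$ over $hK$ is a nonzero constant. The left side therefore gives a nonzero multiple of $\int_N\alpha$. By Mostow's decomposition $G_v=G_0\times_{K_0}\exp(\mathfrak n)K$ (see \cite{Mostow}), the same manifold fibers over $X$ with fibers $K_0h$. The integral of $\overline\beta$ over $K_0h$ is likewise a nonzero constant, and the claim follows.
\end{proof}

For $r=1$, the $K$-orbits in $X$ are represented by $(\cosh\rho,i\sinh\rho,0,\dots,0)$. Here $|\xi|^2=\cosh2\rho$, and the radial density is proportional to $|\sinh2\rho|^{n-2}$. This gives the $K$-Bessel function in the introduction.

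We next construct the correction terms. Write $|x|_\tau$ for the majorant norm of $x\in(V\otimes\R)^r$ at $\tau\in\D$. Fix an archimedean $g$ and $s\in\sigma$, and put $\alpha_x:=(\omega(g)s)(x)$. This form is closed and invariant under the stabilizer $G_x$. Moreover,
\begin{equation}\label{eqn:Gauss}
|\alpha_x|_\tau\ll e^{-c|x|_\tau^2}.
\end{equation}
Here and below, $c$ and $c'$ denote positive constants that are independent of $x$ and $\tau$ once $T=Q(x)$ is fixed.

Suppose that $T$ is positive. The normal exponential map identifies $\D$ with the normal bundle of $\D_x$. Let $\rho$ be the distance to $\D_x$, let $\lambda_t$ be multiplication by $t$ in the fibers, and let $E$ be the Euler vector field. Away from $\D_x$, define
\begin{equation}\label{eqn:psix}
\psi_x:=-\int_1^\infty\lambda_t^*(\iota_E\alpha_x)\frac{dt}t .
\end{equation}

\begin{lemma}\label{lem:Thom}
We have $|\psi_x|_\tau\ll\rho^{1-\kappa}e^{-c|x|_\tau^2}$. For every compact $\kappa$-chain $C$ in $\D$ in general position with respect to $\D_x$,
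\begin{equation}\label{eqn:Thom}
\int_C\alpha_x=(C\cdot\D_x)W_T(g,s)+\int_{\partial C}\psi_x .
\end{equation}
Furthermore, $\alpha_x=W_T(g,s)\delta_{\D_x}+d\psi_x$ as currents.
\end{lemma}
\begin{proof}
The solutions of $Q(x)=T$ form finitely many $G$-orbits, so it suffices to prove the estimate for one $x$. Along a geodesic, $|xa_T^{-1}|_\tau^2$ is a sum of exponentials with positive coefficients. Its logarithm is therefore convex. A unit vector has majorant norm at least $1$ at each place, and all columns of $xa_T^{-1}$ attain this bound precisely on $\D_x$. The unit normal bundle of $\D_x$ is compact modulo $G_x$, so convexity gives
\begin{equation}\label{eqn:growth}
|x|_\tau^2\gg e^{c\rho}\qquad\text{and}\qquad|x|_{\lambda_t\tau}\gg|x|_\tau\quad(t\geq1).
\end{equation}
The curvature of $\D$ is bounded and nonpositive, and comparison of Jacobi fields yields $\|d\lambda_t\|\ll te^{c't\rho}$ for $t\geq1$. Together with \eqref{eqn:Gauss}, this shows that
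$$
\left|\lambda_t^*(\iota_E\alpha_x)\right|_\tau\ll\rho\,t^\kappa e^{c't\rho}\exp\left(-c|x|_\tau^2-ce^{ct\rho}\right).
$$
Substituting $t\mapsto t/\rho$ in \eqref{eqn:psix} proves the bound for $\psi_x$.

Since $\alpha_x$ is closed, we have $t\frac{\partial}{\partial t}\lambda_t^*\alpha_x=d\lambda_t^*(\iota_E\alpha_x)$. By Stokes' theorem, \eqref{eqn:Thom} thus amounts to
$$
\lim_{t\to\infty}\int_C\lambda_t^*\alpha_x=(C\cdot\D_x)W_T(g,s).
$$
The part of $C$ away from $\D_x$ contributes zero by \eqref{eqn:growth}. Near an intersection point, parametrize $C$ as $\zeta\mapsto h(\zeta)\exp(\zeta)$. Here $\zeta$ lies in a small ball $B$ in the normal space, $h(\zeta)\in G_x$, and $h(0)=1$. The image under $\lambda_t$ is then parametrized by $\zeta\mapsto h(\zeta/t)\exp(\zeta)$ on $tB$. By dominated convergence, the integral tends to the integral of $\alpha_x$ over a normal fiber, multiplied by the sign of the intersection. This fiber integral is $W_T(g,s)$ by Theorem \ref{thm:KM} and \eqref{eqn:Wdef}.

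Finally, for a test form $\beta$ we have $\int\lambda_t^*\alpha_x\wedge\beta=\int\alpha_x\wedge\lambda_{1/t}^*\beta$, which tends to $W_T(g,s)\int_{\D_x}\beta$. Since $\rho^{1-\kappa}$ is locally integrable, the equation of currents follows.
\end{proof}

Only finitely many $x$ with $Q(x)=T$ and $\varphi(x)\neq0$ satisfy $\rho<1$ somewhere on a given compact set. Hence
\begin{equation}\label{eqn:psiT}
\psi_T(g,s):=\sum_{Q(x)=T}\varphi(x)\psi_x
\end{equation}
converges absolutely and locally uniformly away from these $\D_x$, and also in $L^1_{\rm loc}$. It is $\Gamma$-invariant.

For the constant term we also need to treat isotropic vectors.

\begin{lemma}\label{lem:isotropic}
For $r=1$, the form $\sum_{x\neq0,\,Q(x)=0}\varphi(x)\alpha_x$ has integral zero over every compact cycle in $Y$.
\end{lemma}
\begin{proof}
Fix a complex place $v$. At $\tau\in\D_v$, write $x=x'+ix''$ with $x',x''\in V_\tau$. These two vectors are orthogonal and have the same length. Let $A$ be the infinitesimal rotation of their span for which $iAx=-x$. Then $\lambda_t(\tau):=\exp(itA)\tau$ defines a flow which multiplies $|x_v|_\tau$ by $e^t$. It commutes with the stabilizer of the line $\C x$, a parabolic subgroup which acts transitively on $\D_v$. Its generator $E$ therefore has constant length, and $\|d\lambda_t\|\leq e^{c't}$.

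By \eqref{eqn:Gauss}, the form $\psi_x:=-\int_0^\infty\lambda_t^*(\iota_E\alpha_x)\,dt$ is a primitive of $\alpha_x$ and satisfies
$$
|\psi_x|_\tau\ll\left(1+|x_v|_\tau^{-c'}\right)e^{-c|x|_\tau^2}.
$$
For nonzero $x$ in a lattice and $\tau$ in a compact set, the product formula bounds $|x_v|_\tau^{-1}$ by a power of $|x|_\tau$. Thus $\sum\varphi(x)\psi_x$ converges locally uniformly. It is $\Gamma$-invariant, and the lemma follows from Stokes' theorem.
\end{proof}

\section{Modularity and completions}\label{sec:modularity}
For a compact $\kappa$-chain $C$ in $Y$, we now set
$$
\Theta_C(g,s):=\int_C\theta(g,s).
$$

\begin{proof}[Proof of Theorem \ref{thm:chains}]
Modularity is inherited from $\theta$. The $T$-th Fourier coefficient of $\theta$ is $\sum_{Q(x)=T}\varphi(x)\alpha_x$. We lift the simplices of $C$ to $\D$ and sum \eqref{eqn:Thom} over $x$ to obtain (1).

By Theorem \ref{thm:KM} and Proposition \ref{prop:lowering}, every component of $L_v\theta$ is the theta function of an exact Schwartz form $d\beta$. Here we use that the factors at the other places are closed. Stokes' theorem shows that the corresponding component of $L_v\Theta_C$ is the integral over $\partial C$ of the theta function of $\beta$. This is (2).
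\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
Since $\theta$ is closed, we may move $C$ into general position. By Theorem \ref{thm:chains}, the function $\Theta_C$ is monogenic and has the stated coefficients for positive $T$. It has moderate growth. It is an eigenfunction of the center of the enveloping algebra, by holomorphy at the real places and by Proposition \ref{prop:lowering} at the complex places. Hence it is an automorphic form.

At a real place, holomorphy forces the $T$-th coefficient to be proportional to the right side of \eqref{eqn:Wreal}. Moderate growth then makes it vanish if $T$ has a negative eigenvalue there. For $r=1$, Lemma \ref{lem:isotropic} shows that the constant term is $\varphi(0)\int_C(\omega(g)s)(0)$, and the integrand is $G$-invariant. If $n$ is odd, then so is $k$. In this case $\omega(g)s$ is an odd function at each complex place and vanishes at $0$.
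\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Let $\Delta^{-1}$ be the Green operator of $Y$, and put $\widehat\Psi:=d^*\Delta^{-1}\theta$. This form is smooth on $Y$ and modular in $g$. By Lemma \ref{lem:Thom}, its $T$-th coefficient is
$$
W_T\,d^*\Delta^{-1}\delta_{Z(T)}+d^*\Delta^{-1}d\psi_T=W_T\mathcal F_T+\mathcal G_T.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Bianchi}]
Let $V$ be the space of binary forms with $Q(P)=D$, and let $\varphi$ be the characteristic function of the closure of $\mathcal L$. The Gaussian at $\tau$ is $e^{-4\pi M_P(\tau)}$. Identify $P$ with $X_P:=\left(\begin{smallmatrix}b&2c\\-2a&-b\end{smallmatrix}\right)$ and the point $h\tau_0$ with the Hermitian matrix $B:=h\overline h^{\,t}$, where $h\in\SL_2(\C)$. The $1$-form $\beta_P:=\frac12\tr(X_P\,dB\,B^{-1})$ is equivariant and linear in $P$. By Schur's lemma, $\Omega(P)$ is a constant multiple of $*\beta_P$. The constant is real, since both forms are real at $\tau_0$ when $X_P$ is Hermitian.

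For $P=[0,b,0]$, use the coordinates $t:=\frac12\log(|\tau_1|^2+\tau_2^2)$, $\vartheta:=\arg\tau_1$, and the distance $\rho$ to $S_P$. The metric is $d\rho^2+\sinh^2\!\rho\,d\vartheta^2+\cosh^2\!\rho\,dt^2$, and $M_P=|b|^2\cosh2\rho$. We find that
$$
\beta_P=b\,\frac{\tau_1d\overline\tau_1+\tau_2d\tau_2}{\tau_2^2}=b\left(\cosh^2\!\rho\,dt-i\sinh^2\!\rho\,d\vartheta\right),\qquad *\beta_P=\frac b2\sinh2\rho\;d\rho\wedge(d\vartheta+i\,dt).
$$
Thus $*\overline{\beta_P}=\frac\pi2\,dM_P\wedge\eta_P$. By equivariance this holds whenever $D\neq0$. Letting $b\to0$ in $[0,b,c]$ extends it to all $P\neq0$. For a real constant $c_0\neq0$, we therefore have, away from $S_P$,
\begin{equation}\label{eqn:ternary}
\omega\big(\bn(u)\bm(\sqrt y)\big)\begin{pmatrix}\Omega(z)\\ \Omega(w)\end{pmatrix}(P)=-c_0\,y\,e(2\re Du)\;d\left(e^{-4\pi M_Py}\begin{pmatrix}\overline{\eta_P}\\ \eta_P\end{pmatrix}\right).
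\end{equation}

Integrate \eqref{eqn:ternary} over a chain $C$ in general position with $\partial C=\gamma$, removing small discs around its intersections with $S_P$. Since $M_P=|D|$ on $S_P$, Stokes' theorem gives $c_0$ times the term indexed by $P$ in $\Psi_\gamma+\Psi_\gamma^*$.

The linking number of $\gamma$ with a geodesic is bounded by the number of edges of $\gamma$. It vanishes unless $S_P$ meets $C$, which forces $M_P(\tau_0)\ll|D|$. Hence $\Psi_\gamma$ converges absolutely. The series $\Theta_C$ converges absolutely, so $\Psi^*_\gamma$ does as well, and $\Theta_C=c_0(\Psi_\gamma+\Psi_\gamma^*)$. The invariance follows because $\varphi$ is fixed by an open subgroup of $\Mp_2(\A_f)$.
\end{proof}

\section{Cusp forms of weight $3/2$}\label{sec:converse}
In this section $(n,r)=(3,1)$. For $a\in F^\times$, let $V_a$ be the space with quadratic form $ax_1^2+x_2x_3$. We use two known results.
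\begin{itemize}
\item[(a)] (Waldspurger \cite{Waldspurger}, see also \cite{PS}.) Let $\pi$ be a genuine cuspidal representation of $\Mp_2(\A)$ which is orthogonal to all unary theta functions. Then the Petersson products of the theta functions of $V_a$ with the elements of $\pi$ are cusp forms on $\SO(V_a)$. They are not all zero if the $a$-th Fourier coefficient does not vanish on $\pi$.
\item[(b)] (Borel \cite{Borel}.) A nonzero cuspidal harmonic form on an arithmetic quotient has nonzero de Rham class.
\end{itemize}

We also need the Fock model $\C[z_1,z_2,z_3]$ at a real place of signature $(2,1)$, which is described in \cite{KM90}. The monomial $z_1^{i}z_2^{j}z_3^{l}$ has weight $i+j-l+\frac12$. Up to nonzero constants in each term, a basis element $X_j$ of $\p$ acts by $z_jz_3+\partial_j\partial_3$ for $j=1,2$, and the raising operator acts by $z_1^2+z_2^2+\partial_3^2$. The form $s_{\rm KM}$ is a multiple of $z_1X_1^*+z_2X_2^*$.

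Let $\ell_v$ be the span of the coefficients of the forms in $\sigma_v$. It is spanned by $z_1,z_2$ if $v$ is real, and it consists of all linear forms in $(z,w)$ if $v$ is complex.

\begin{lemma}\label{lem:generate}
The $\sigma_v$-isotypic part of the Fock model is generated by $\ell_v$ under the Lie algebra of $G_v$.
\end{lemma}
\begin{proof}
For real $v$, a monomial of weight $3/2$ is the product of $z_1$ or $z_2$ and factors $z_jz_3$. For complex $v$, the first fundamental theorem for $\SL_2$ shows that the isotypic part is spanned by products of a linear form and components of $\mu$. In both cases the additional factors are the leading terms of the action of $\p$. The claim follows by induction on the degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
The unary theta functions of weight $\sigma$ come from forms $ax^2$ with $a$ positive and from linear polynomials in the Fock model. They are cuspidal, because these polynomials are odd. They are also monogenic, because at a complex place $\p'_v$ maps linear polynomials to cubic ones, which have type $\sigma(3)$.

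Let $\mathcal S_0$ be the span of these functions and of all $\Theta_C$ for the spaces $V_a$ with $a$ positive. It is stable under $\Mp_2(\A_f)$, which acts through $\varphi$. By Theorem \ref{thm:cycles}, all constant terms vanish, so $\mathcal S_0\subseteq\mathcal S$. Monogenicity fixes the eigenvalues of the Casimir operators, so $\mathcal S$ is admissible. If $\mathcal S_0\neq\mathcal S$, there is therefore a nonzero $f\in\mathcal S$ orthogonal to $\mathcal S_0$.

Let $\pi$ be the representation generated by the components of $f$. These components are orthogonal to every unary theta function, since only the $\sigma$-isotypic part can contribute. The same then holds for $\pi$. Choose $a$ such that $f$ has a nonzero $a$-th Fourier coefficient. This $a$ is positive, and we take $V=V_a$. Write $\theta_\Phi$ for the theta function of a Schwartz function $\Phi$.

By (a), the cusp form $\langle\theta_\Phi,f'\rangle$ is nonzero for some $\Phi$ and some $f'\in\pi$. By density we may take $\Phi_\infty$ in the Fock model. Transferring the action of the metaplectic group from $f'$ to $\Phi$, we may assume that $f'=f(\cdot,s')$ and that $\Phi_\infty$ is $\sigma$-isotypic. By Lemma \ref{lem:generate}, we may even take $\Phi_\infty\in\bigotimes_v\ell_v$. The group $\SO(V)(F)$ meets every archimedean component, and translation by a finite adelic element only changes $\varphi$. Hence, for suitable $\varphi$ and $s$ and an arithmetic $\Gamma$,
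$$
\eta:=\big\langle\theta(\cdot,s),f(\cdot,s')\big\rangle
$$
is a nonzero closed cuspidal $\kappa$-form on $Y$.

We claim that $\eta$ is coclosed, and we check this one place at a time. At a real place, $d^*s_{\rm KM}$ is a multiple of $(z_1^2+z_2^2)z_3$. This is the image of a multiple of $z_3$ under the raising operator, so its theta function is orthogonal to the holomorphic form $f$. At a complex place, Lemma \ref{lem:d} shows that the coefficients of $d{*}\Omega(z)$ are, up to a constant, the entries of
$$
(z\times w)\times z=(z,z)w-(z,w)z .
$$
They lie in $\omega(\p'_v)\ell_v$, and the same holds for $\Omega(w)$. If $X\in\p'_v$ and $\Phi_v\in\ell_v$, then
$$
\big\langle\theta_{\omega(X)\Phi},f(\cdot,s')\big\rangle=-\big\langle\theta_\Phi,\overline Xf(\cdot,s')\big\rangle=0 .
$$
Indeed, $\Phi_v$ has type $\sigma(1)$, while $\overline Xf(\cdot,s')$ has type $\sigma(3)$ because $f$ is monogenic. This proves the claim.

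By (b), there is a compact cycle $C$ with $\int_C\eta\neq0$. This integral equals $\langle\Theta_C(\cdot,s),f(\cdot,s')\rangle$, which contradicts the choice of $f$. We conclude that $\mathcal S_0=\mathcal S$.

It remains to prove integrality. The functions $\Theta_C$ are spanned by those for which $C$ is integral and $\varphi$ takes integer values, and then $C\cdot Z(T)\in\Z$. For the unary theta functions, we integrate \eqref{eqn:ternary} over a normal fiber. This shows that at a complex place $W_{T,v}(\bn(u)\bm(\sqrt y))$ is a constant multiple of
$$
\frac{y}{|a_T|^2}\begin{pmatrix}a_T\\ \overline{a_T}\end{pmatrix}e^{-4\pi|T|y}e(2\re Tu).
$$
Consider the term indexed by $x$ in a unary theta function, so that $T=ax^2$. Up to constants depending only on $a$, its local factor is $\pm|x_v|^2W_{T,v}$ at a complex place and $x_vW_{T,v}$ at a real place. After rescaling, the $T$-th coefficient is therefore
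$$
\sum_{ax^2=T}\pm\varphi(x)N_{F/\Q}(x).
$$
For integer-valued $\varphi$ these are rational numbers with bounded denominators. Thus $\mathcal S$ is spanned by forms with integral coefficients, and we may choose a basis among them.
\end{proof}

\end{document}
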